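\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{df}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dd}{\,{\rm d}}
\renewcommand{\div}{\mathop{\mathrm{div}}\nolimits}
\newcommand{\curl}{\mathop{\mathrm{curl}}}
\newcommand{\dist}{\mathop{\mathrm{dist}}}
\newcommand{\weakto}{\rightharpoonup}
\newcommand{\tv}{\mathrm{tv}}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\BS}{\mathrm{BS}}
\newcommand{\QED}{\mbox{}\hfill$\Box$}

\begin{document}

\title{Uniqueness and stability of viscous flows originating\\
from arbitrary axisymmetric vorticity measures}
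\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The axisymmetric Navier-Stokes equations without swirl are proved to be
globally well-posed when the initial vorticity is any finite signed
measure on the meridian half-plane. Uniqueness was previously known for
measures with small atomic part, and for finitely many circular filaments
of the same sign. The solution depends on the data in a Lipschitz way,
uniformly in time, with a constant that involves only the total variation.
It is globally stable under three-dimensional perturbations that are small
in $\BMO^{-1}$. If the circulation of each filament is below a universal
threshold, the solution is also unique among all three-dimensional flows
that obey the natural scale-invariant bounds, with arbitrarily large
constants. For stronger filaments we do not settle this last question, but
we reduce it to the case of a straight filament.
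\end{abstract}

\section{Introduction}\label{sec1}

An axisymmetric flow without swirl is a superposition of coaxial vortex
rings. It is described by the way circulation is distributed over a
meridian half-plane, that is, by a signed measure. Atoms of this measure
are circular vortex filaments, and measures carried by curves are vortex
sheets. The total variation is invariant under the scaling of the
Navier-Stokes equations, so finite measures form a natural class of initial
data. In the plane, the corresponding Cauchy problem is well-posed by the
results of Gallay and Wayne \cite{GW} and of Gallagher and Gallay
\cite{GG}.

The axisymmetric theory has remained incomplete. Gallay and \v{S}ver\'ak
\cite{GS1} proved well-posedness when the atomic part of the measure is
small compared to the viscosity. For one filament of arbitrary strength, a
solution was constructed by Feng and \v{S}ver\'ak \cite{FS} and shown to be
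unique by Gallay and \v{S}ver\'ak \cite{GS2}. L\'evy and Liu \cite{LL}
extended this to finitely many filaments of the same sign. Two questions
are left open in \cite{GS2}. The first is whether an arbitrary finite
measure determines the axisymmetric solution. The second is whether a
solution without symmetry can emerge from the same data. We answer the
first question completely and the second one in part.

We normalize the viscosity and the density to one, and consider
\begin{equation}\label{NS}
  \partial_t u + (u\cdot\nabla)u \,=\, \Delta u - \nabla\Pi\,, \qquad
  \div u \,=\, 0\,, \qquad x \in \R^3\,.
\end{equation}
For a general viscosity $\nu$, replace $t$ by $\nu t$ and circulations
$\Gamma$ by $\Gamma/\nu$ in what follows. In cylindrical coordinates, a
flow without swirl has velocity $u = u_re_r + u_ze_z$ and vorticity
$\omega = \omega_\theta e_\theta$, where
\begin{equation}\label{omeq}
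  \partial_t\omega_\theta + \div_*(u\,\omega_\theta) \,=\,
  \Bigl(\partial_r^2 + \partial_z^2 + \frac1r\partial_r - \frac1{r^2}\Bigr)
  \omega_\theta
\end{equation}
in the half-plane $\Omega = \{(r,z)\,|\,r>0\}$. Here $\div_* f =
\partial_rf_r + \partial_zf_z$, and $u = \BS[\omega]$ is given by the
Biot-Savart law. The spaces $L^q(\Omega)$ are defined with the measure
${\rm d}r\dd z$, and $\cM(\Omega) = C_0(\Omega)'$ is the space of finite
signed measures. Let $S(t)$ be the semigroup generated by the right-hand
side of \eqref{omeq} with Dirichlet condition on the axis. A {\em mild
solution} on $(0,T)$ is a function $\omega_\theta \in
C^0((0,T),L^1(\Omega)\cap L^\infty(\Omega))$ such that
\begin{equation}\label{omint}
  \omega_\theta(t) \,=\, S(t-t_0)\omega_\theta(t_0) - \int_{t_0}^t
  S(t-s)\div_*(u\,\omega_\theta)(s)\dd s\,, \qquad 0<t_0<t<T\,.
\end{equation}
To $p \in \Omega$ we associate the circle $\cC_p \subset \R^3$ with
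cylindrical coordinates $(r,z) = p$. To $\mu \in \cM(\Omega)$ we associate
the vorticity $\omega_0^\mu$ and the velocity $u_0^\mu$ defined by
\[
  \langle\omega_0^\mu,\varphi\rangle \,=\, \int_\Omega\Bigl(\oint_{\cC_p}
  \varphi\cdot e_\theta\dd\ell\Bigr)\dd\mu(p)\,, \qquad
  u_0^\mu \,=\, \BS[\omega_0^\mu]\,.
\]

\begin{thm}\label{thm1}
For every $\mu \in \cM(\Omega)$, equation \eqref{omeq} has a global mild
solution $\omega_\theta^\mu$ such that
\begin{equation}\label{omcond}
  \sup_t\|\omega_\theta(t)\|_{L^1(\Omega)} < \infty\,, \qquad
  \omega_\theta(t)\dd r\dd z \weakto \mu \quad\hbox{as } t\to0\,.
\end{equation}
Any mild solution on $(0,T)$ satisfying \eqref{omcond} coincides with it.
Let $u^\mu$ denote its velocity.

\smallskip\noindent{\rm (i)} For every $M>0$ there is a constant $C(M)$
such that, if $\|\mu\|_\tv, \|\mu'\|_\tv \le M$, then for all $t>0$
\begin{align}\label{lip1}
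  \|\omega_\theta^\mu(t)-\omega_\theta^{\mu'}(t)\|_{L^1(\Omega)} +
  t\|\omega_\theta^\mu(t)-\omega_\theta^{\mu'}(t)\|_{L^\infty(\Omega)}
  \,&\le\, C(M)\|\mu-\mu'\|_\tv\,, \\ \label{lip2}
  \sqrt t\,\|u^\mu(t)-u^{\mu'}(t)\|_{L^\infty} \,&\le\, C(M)\sup_{s>0}
  \sqrt s\,\|e^{s\Delta}(u_0^\mu-u_0^{\mu'})\|_{L^\infty}\,.
\end{align}
{\rm (ii)} For $1<q\le\infty$, one has $t^{1-1/q}\|\omega_\theta^\mu(t) -
S(t)\mu\|_{L^q(\Omega)} \to 0$ as $t\to0$. If $\mu = \sum_{i=1}^N
\Gamma_i\delta_{p_i}$ with $\Gamma_i\in\R$, $p_i = (r_i,z_i)$ and $d =
\min_{i\ne j}|p_i-p_j| > 0$, then
\begin{equation}\label{short}
  \Bigl\|\omega_\theta^\mu(t) - \sum_{i=1}^N\frac{\Gamma_i}{4\pi t}\,
  e^{-|\,\cdot\,-p_i|^2/(4t)}\Bigr\|_{L^1(\Omega)} \,\le\, C\Bigl(
  \frac{\sqrt t}{d} + \sum_{i=1}^N\frac{\sqrt t}{r_i}\log\frac{r_i}{\sqrt t}
  \Bigr)
\end{equation}
whenever $2\sqrt t \le \min_i r_i$, where $C$ depends only on
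$\Gamma_1,\dots,\Gamma_N$.
\end{thm}

To discuss flows without symmetry we use the Morrey norms
\[
  [f]_k \,=\, \sup_{x\in\R^3,\,R>0}\,\frac1{R^k}\int_{B_{x,R}}|f|\,,
  \qquad k = 1,2\,,
\]
which are defined for functions and for measures.

\begin{df}\label{defcrit}
A {\em critical solution} on $(0,T]$ is a smooth solution of \eqref{NS} on
$\R^3\times(0,T]$ such that
\begin{equation}\label{Kdef}
  K \,:=\, \sup_t\Bigl(\sqrt t\,\|u(t)\|_{L^\infty} + [u(t)]_2 +
  [\omega(t)]_1\Bigr) \,<\, \infty\,, \qquad \omega = \curl u\,.
\end{equation}
It is {\em global} if this holds on $(0,\infty)$. Its {\em initial
vorticity} is the limit of $\omega(t)$ in the sense of distributions as
$t\to0$, which always exists.
\end{df}

This is the class proposed in \cite[Section~1, comment~6]{GS2}. The bound
on $[u]_2$ only expresses that $u = \BS[\omega]$, and bounds on all
derivatives follow from \eqref{Kdef}. A {\em straight filament} of
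circulation $\alpha\in\R$ is the measure $\alpha e\dd\ell$ carried by a
line with unit direction $e$. It generates an explicit critical solution,
the {\em Oseen column}. If the line is the $x_3$-axis and $x_h =
(x_1,x_2)$, this solution is
\begin{equation}\label{Oseen}
  U(x,t) \,=\, \frac{\alpha}{2\pi}\,\frac{(-x_2,x_1,0)}{|x_h|^2}
  \Bigl(1-e^{-|x_h|^2/(4t)}\Bigr)\,.
\end{equation}
We allow $\alpha=0$, so the zero solution is an Oseen column.

\begin{thm}\label{thm2}
There is a universal constant $\alpha_0>0$ with the following property. Let
$\mu\in\cM(\Omega)$, and let $u$ be a critical solution on $(0,T]$ with
initial vorticity $\omega_0^\mu$. Assume that each atom $p$ of $\mu$
satisfies at least one of the following conditions:
\begin{itemize}
\item[\rm(a)] $|\mu(\{p\})| \le \alpha_0$;
\item[\rm(b)] for every $R>0$, $\ \sup\{t\,|(e_\theta\cdot\nabla)u(x,t)| :
\dist(x,\cC_p)\le R\sqrt t\,\} \to 0$ as $t\to0$;
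\item[\rm(c)] the Oseen column is the only global critical solution
originating from a straight filament of circulation $\mu(\{p\})$.
\end{itemize}
Then $u = u^\mu$ on $(0,T]$.
\end{thm}

\begin{thm}\label{thm3}
For every $M>0$ there exist $\epsilon, C>0$ such that the following holds
whenever $\|\mu\|_\tv\le M$.

\smallskip\noindent{\rm(i)} A critical solution $u$ with initial vorticity
$\omega_0^\mu$ such that $\limsup_{t\to0}\sqrt t\,\|u(t)-u^\mu(t)
\|_{L^\infty} \le \epsilon$ is equal to $u^\mu$.

\smallskip\noindent{\rm(ii)} If $v_0$ is divergence-free and
$\|v_0\|_{\BMO^{-1}}\le\epsilon$, then \eqref{NS} has a smooth global
solution $u$ with initial data $u_0^\mu+v_0$, and $\sqrt t\,\|u(t)-u^\mu(t)
\|_{L^\infty} \le C\|v_0\|_{\BMO^{-1}}$ for all $t>0$.
\end{thm}

Several remarks help to place these statements.

\medskip{\bf 1.} Theorem~\ref{thm1} settles the problem raised in
\cite[Remark~2.6]{GS2}. The filaments may have both signs, be infinitely
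many, accumulate on the axis, or lie inside vortex sheets. For $N=1$,
estimate \eqref{short} is the one proved in \cite{GS2}, and we use that
case to obtain the general one. The single-filament results of \cite{GS2}
are not used anywhere else.

\smallskip{\bf 2.} There is little room beyond finite measures. Cadiot,
Ionescu, Jia and Palasek \cite{CIJP} have constructed two axisymmetric
solutions without swirl with the same data. Their example rests on a
self-similar flow whose initial vorticity is a multiple of
$rz(r^2+z^2)^{-2}$. The total variation of that function diverges only
logarithmically at the origin.

\smallskip{\bf 3.} The Lipschitz bounds hold for all times, and
\eqref{lip2} involves only the $\dot B^{-1}_{\infty,\infty}$ distance
between the data. For comparison, local Lipschitz dependence in the plane
is due to Bedrossian and Masmoudi \cite{BM}. Tan, Wang and Wu \cite{TWW}
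recently proved well-posedness and local analytic dependence for all finite
measures in a two-dimensional half-plane with no-slip condition. Our
constants $C(M)$ come from a compactness argument and are not explicit.

\smallskip{\bf 4.} The threshold $\alpha_0$ depends neither on $\mu$ nor on
the bound $K$ of the competing solution. So Theorem~\ref{thm2} answers the
second question of \cite{GS2} for a ring of small circulation, and for
every measure without atoms. This does not follow from the small data
theory \cite{GM,KT}, where uniqueness holds among small solutions. Jia
\cite{Jia} removed that restriction for small data in $L^{3,\infty}$ by
energy estimates, but the velocity of a filament is not locally square
integrable.

\smallskip{\bf 5.} Only finitely many atoms can violate (a). Condition (b)
holds for every axisymmetric solution, with or without swirl, so it is also
necessary for the conclusion. It is close in spirit to the criterion of
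Bedrossian and Golding \cite{BG} for the straight filament.
Theorem~\ref{thm3} is related to the work of Bedrossian, Germain and
Harrop-Griffiths \cite{BGH}. They proved global stability of the Oseen
column in a critical space, and local well-posedness for one smooth closed
filament among solutions close to a Gaussian profile.

\smallskip{\bf 6.} We do not know whether (c) holds for large circulation.
Unconditional three-dimensional uniqueness for a strong ring therefore
remains open. Theorem~\ref{thm2} shows that it can fail only if it fails
for the straight filament of the same strength.

\medskip
The proofs use neither positivity nor a decomposition of $\mu$. In
Section~\ref{sec2} we rescale the difference of two solutions at points
where its scale-invariant size is almost maximal, and we normalize it. This
produces a nonzero solution of the equation linearized at a blow-up limit.
Such a limit originates from a straight filament, possibly of zero
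strength. In Sections~\ref{sec3} and \ref{sec4} we prove Liouville theorems
which identify the limit as an Oseen column and rule out the linearized
solution. Section~\ref{sec5} contains the proofs of the main results, and
three auxiliary lemmas are proved in the appendix.

Several ingredients have antecedents. Blow-up at the initial time is used
to identify the Oseen vortex in \cite{GG,GS2,BG,TWW}. The cancellation
behind Proposition~\ref{linear} is due to Gallay and Wayne \cite{GW}. That
derivatives along the filament are of lower order, frequency by frequency,
was observed in \cite{BGH}. A gain of spatial decay by iterating the
linearized integral equation, and an energy estimate relative to a
time-shifted flow, both appear in a planar setting in \cite{TWW}. The
weighted energy method of Section~\ref{sec4} follows Fern\'andez-Dalgo and
Lemari\'e-Rieusset \cite{FL}.

\section{General properties of critical solutions}\label{sec2}

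\subsection{Known results on the axisymmetric equation}\label{sec21}

We use the following facts from \cite{GS1} and \cite[Section~2]{GS2}. The
semigroup $S(t)$ is the restriction of the heat semigroup, in the sense
that $(S(t)\mu)e_\theta = e^{t\Delta}\omega_0^\mu$. For $1\le q\le\infty$,
with all norms taken on $\Omega$,
\begin{equation}\label{Sest}
  \|S(t)\mu\|_{L^q} \le \frac{C\|\mu\|_\tv}{t^{1-1/q}}\,, \qquad
  \|S(t)\div_*f\|_{L^q} \le \frac{C\|f\|_{L^q}}{t^{1/2}}\,, \qquad
  \|u\|_{L^4} \le C\|\omega_\theta\|_{L^{4/3}}\,.
\end{equation}
Initial data in $L^1(\Omega)$ generate a global mild solution, whose $L^1$
norm is nonincreasing. If a mild solution satisfies
$\|\omega_\theta(t)\|_{L^1(\Omega)}\le M$ for all $t$, its velocity is a
smooth solution of \eqref{NS}, and
\begin{equation}\label{apriori}
  t\|\omega_\theta(t)\|_{L^\infty} + \sqrt t\,\|u(t)\|_{L^\infty}
  \,\le\, C(M)\,.
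\end{equation}
If moreover $\omega_\theta(t)\weakto\mu$, then \eqref{omint} holds with
$t_0=0$ and $\omega_\theta(0)=\mu$.

A circle meets a ball of radius $R$ in an arc of length at most $2\pi R$.
Hence
\begin{equation}\label{morrey}
  [\omega_0^\mu]_1 \,\le\, 2\pi\|\mu\|_\tv\,.
\end{equation}
Splitting the Biot-Savart integral into a near and a far part gives
$[\BS[\omega]]_2\le C[\omega]_1$. For any test field $\varphi$ on $\R^3$,
the function $p\mapsto\oint_{\cC_p}\varphi\cdot e_\theta\dd\ell$ belongs to
$C_0(\Omega)$. It follows that a mild solution satisfying \eqref{omcond} is
a critical solution on $(0,T']$ for all $T'<T$, with initial vorticity
$\omega_0^\mu$ and with $K\le C(M)$.

\subsection{The integral equation in three dimensions}\label{sec22}

A harmonic field with $[f]_2<\infty$ vanishes, by the mean value property.
So {\em a field with $[f]_2<\infty$ is determined by its divergence and its
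curl}. We also use the elementary bounds
\begin{equation}\label{elem}
  \|e^{t\Delta}f\|_{L^\infty} \le C\,t^{(k-3)/2}[f]_k\,, \qquad
  [h*f]_k \le \|h\|_{L^1}[f]_k\,, \qquad k=1,2\,.
\end{equation}
Let $\PP$ be the Leray projection. The kernel of $e^{t\Delta}\PP\div$ is
smooth and bounded by $C(|x|+\sqrt t)^{-4}$. We set
\[
  \cB(u,v)(t) \,=\, \int_0^te^{(t-s)\Delta}\PP\div(u\otimes v+v\otimes u)(s)
  \dd s\,.
\]
Let $Y_T$ and $Z_T$ be the Banach spaces of continuous vector fields on
$\R^3\times(0,T]$, or on $\R^3\times(0,\infty)$ if $T=\infty$, with norms
\[
  \|v\|_{Y_T} \,=\, \sup_t\sqrt t\,\|v(t)\|_{L^\infty}\,, \qquad
  \|u\|_{Z_T} \,=\, \|u\|_{Y_T} + \sup_t\,[u(t)]_2\,.
\]
The next two lemmas are proved in Section~\ref{sec6}. In the first one, it
is essential that only one of the two factors is required to lie in $Z_T$.

\begin{lem}\label{bilinear}
There is a universal constant $C$ such that
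\begin{equation}\label{Best}
  \|\cB(u,v)\|_{Y_T} \le C\|u\|_{Y_T}^{1/2}\|u\|_{Z_T}^{1/2}\|v\|_{Y_T}\,,
  \qquad \|\cB(u,v)\|_{Z_T} \le C\|u\|_{Z_T}\|v\|_{Y_T}\,.
\end{equation}
If $(u_n)$ is bounded in $Z_1$ and $(v_n)$ in $Y_1$, then $\cB(u_n,v_n)$ is
relatively compact for locally uniform convergence on $\R^3\times(0,1]$. If
in addition $u_n\to u\in Z_1$ and $v_n\to v\in Y_1$ pointwise, then
$\cB(u_n,v_n)\to\cB(u,v)$.
\end{lem}

\begin{lem}\label{critical}
A critical solution has an initial vorticity $\omega_0$ with
$[\omega_0]_1\le K$. If $u_0=\BS[\omega_0]$, then
\begin{equation}\label{uint}
  u \,=\, e^{t\Delta}u_0 - \tfrac12\cB(u,u)\,, \qquad
  \|\partial_t^j\nabla^ku(t)\|_{L^\infty} \,\le\, C_{jk}(K)\,
  t^{-j-(k+1)/2}\,.
\end{equation}
Consider critical solutions with a common bound $K$, defined either on
$(0,1]$ or on intervals $(0,T_n]$ with $T_n\to\infty$. A subsequence
converges locally uniformly, with all derivatives, to a critical solution,
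which is global in the second case. Along that subsequence the initial
vorticities converge in the sense of distributions to that of the limit,
and the heat flows $e^{t\Delta}u_0$ and $e^{t\Delta}\omega_0$ converge
pointwise.
\end{lem}

In particular, two critical solutions $u^1,u^2$ satisfy
\begin{equation}\label{diff}
  v + \cB(\bar u,v) \,=\, e^{t\Delta}(u_0^1-u_0^2)\,, \qquad\hbox{where}
  \quad v = u^1-u^2\,, \quad \bar u = \tfrac12(u^1+u^2)\,.
\end{equation}
Note also that an Oseen column is the heat flow of its initial data, so
that $\cB(U,U)=0$, and that $|U|\le C|\alpha|(|x_h|+\sqrt t)^{-1}$ in
\eqref{Oseen}.

\subsection{Blow-up at the initial time}\label{sec23}

Given $x_n\in\R^3$ and $\lambda_n\to0$, we write $u^{(n)}(x,t) = \lambda_n
u(x_n+\lambda_nx,\lambda_n^2t)$. If $u$ is a critical solution, any locally
uniform limit of such a sequence is called a {\em tangent flow} of $u$. By
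Lemma~\ref{critical}, tangent flows exist along a subsequence and are
global critical solutions.

\begin{lem}\label{tangent}
Let $u_\infty$ be a tangent flow of a critical solution with initial
vorticity $\omega_0^\mu$. Then one of the following holds.
\begin{itemize}
\item The initial vorticity of $u_\infty$ is zero.
\item There is an atom $p$ of $\mu$ such that, along a subsequence,
$\dist(x_n,\cC_p)=\cO(\lambda_n)$, and $u_\infty$ originates from a
straight filament with circulation $\mu(\{p\})$ and direction
$\lim e_\theta(x_n)$.
\end{itemize}
If instead the initial vorticity is $e_2\dd\mu(x_1,x_3)\dd x_2$, with $\mu$
a finite measure on $\R^2$, then $u_\infty$ originates from a straight
filament with direction $e_2$.
\end{lem}

\begin{proof}
Let $p_n\in\bar\Omega$ be the coordinates $(r,z)$ of $x_n$, and let $D_n$
be the part of $\Omega$ at distance less than $\lambda_nR$ from $p_n$. The
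mass of the rescaled initial vorticity in $B_{0,R}$ is at most
$2\pi R\,|\mu|(D_n)$. If a subsequence of $p_n$ tends to the axis or to
infinity, then $D_n$ leaves every compact subset of $\Omega$, so
$|\mu|(D_n)\to0$ along it. Otherwise we may assume that $p_n\to p\in\Omega$.
Then $|\mu|(D_n\setminus\{p\})\to0$, so only the circle $\cC_p$
contributes. Along a subsequence, the rescaled circles either escape to
infinity or converge to a line. The planar case is identical.
\end{proof}

\begin{lem}\label{blowup}
Let $u^1,u^2$ be critical solutions on $(0,T]$ and $\bar u =
\frac12(u^1+u^2)$. Suppose that $v\in Y_T$ is nonzero and $v+\cB(\bar u,v)
=0$. Then there exist $x_n\in\R^3$, $\lambda_n\to0$ and $c_n>0$ such that
\begin{itemize}
\item $(u^j)^{(n)}$ converges to a tangent flow $u^j_\infty$ for $j=1,2$;
\item $v_n=v^{(n)}/c_n$ satisfies $\|v_n\|_{Y_1}\le1$ and converges locally
uniformly to some $v_\infty\ne0$;
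\item $v_\infty+\cB(\bar u_\infty,v_\infty)=0$ on $(0,1]$, where
$\bar u_\infty=\frac12(u^1_\infty+u^2_\infty)$.
\end{itemize}
\end{lem}

\begin{proof}
If $v$ vanishes on $(0,t_0]$, then
\begin{equation}\label{gronwall}
  \|v(t)\|_{L^\infty} \,\le\, C\,t_0^{-1/2}\int_{t_0}^t(t-s)^{-1/2}
  \|v(s)\|_{L^\infty}\dd s\,,
\end{equation}
and $v\equiv0$ by Gronwall's lemma. So $c_n:=\|v\|_{Y_{T/n}}$ is positive.
Choose $x_n$ and $\lambda_n^2\le T/n$ such that $\lambda_n|v(x_n,
\lambda_n^2)|\ge c_n/2$. Then $\|v_n\|_{Y_1}\le1$, $|v_n(0,1)|\ge1/2$, and
$v_n=-\cB(\bar u^{(n)},v_n)$. Lemmas~\ref{bilinear} and \ref{critical} give
the conclusion along a subsequence.
\end{proof}

\section{Rigidity of the Oseen column}\label{sec3}

In this section the circulation $\alpha$ is arbitrary, and we choose
coordinates in which $U$ is given by \eqref{Oseen}.

\subsection{A Liouville theorem for the linearized equation}\label{sec31}

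\begin{prop}\label{linear}
If $v\in Y_T$ satisfies $v+\cB(U,v)=0$, then $v=0$.
\end{prop}

\begin{proof}
{\bf Step 1: }{\it Reduction to two dimensions.} Suppose that $v\ne0$. Let
$\chi$ be a Schwartz function on $\R$ with integral one and compactly
supported Fourier transform. For large $k$, the convolution of $v$ with
$k\chi(kx_3)$ in the variable $x_3$ is nonzero. It solves the same
equation, because $U$ does not depend on $x_3$. By Bernstein's inequality
we may thus assume that $\|\partial_3v(t)\|_{L^\infty}\le
Ck\|v(t)\|_{L^\infty}$.

Apply Lemma~\ref{blowup} with $u^1=u^2=U$. Since $|\partial_3v_n|\le
Ck\lambda_nt^{-1/2}$, the limit $v_\infty$ does not depend on $x_3$. A
tangent flow of $U$ is either a translate of $U$ or zero, and the second
case is impossible because $v_\infty\ne0$. It is therefore enough to prove
the proposition when $T=1$ and $v$ is independent of $x_3$. In the rest of
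the proof, $x\in\R^2$.

\medskip\noindent{\bf Step 2: }{\it Algebraic decay.} Integrating the
kernel in the third variable, we obtain
\[
  |v(x,t)| \,\le\, C\int_0^t\!\int_{\R^2}\frac{|v(y,s)|}{(|x-y|+\sqrt{t-s})^3
  \,(|y|+\sqrt s)}\dd y\dd s\,.
\]
Let $(P_k)$ denote the bound $|v|\le Ct^{-1/2}(1+|x|/\sqrt t)^{-k}$. We
claim that $(P_k)$ implies $(P_{k+1})$ for $k\in\{0,\frac12,\frac32\}$. By
scaling it suffices to consider $t=1$ and $|x|\ge1$. The region
$|y|\ge|x|/2$ contributes at most
\[
  C|x|^{-k-1}\int_0^1s^{(k-1)/2}(1-s)^{-1/2}\dd s\,.
\]
The region $|y|\le|x|/2$ contributes at most
\[
  \frac{C}{|x|^3}\int_0^1s^{(k-1)/2}\int_{|y|\le|x|}\frac{{\rm d}y}{(|y|+
  \sqrt s)^{k+1}}\dd s\,,
\]
which is $\cO(|x|^{-k-2})$ if $k<1$ and $\cO(|x|^{-3})$ if $k=3/2$. This
proves the claim. Starting from $(P_0)$, we obtain successively $(P_1)$,
$(P_{1/2})$, $(P_{3/2})$ and $(P_{5/2})$.

The field $v$ is divergence-free. On $[t/2,t]$ it is a bounded mild
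solution of the Navier-Stokes equations linearized at the smooth field $U$,
so parabolic smoothing gives $|\nabla^jv|\le C_jt^{-(j+1)/2}$ for all $j$.
The third component solves $\partial_tv_3+U\cdot\nabla v_3=\Delta v_3$, so
its norm in $L^1(\R^2)$ is nonincreasing. By $(P_{5/2})$ that norm is
$\cO(\sqrt t)$. Hence $v_3=0$.

\medskip\noindent{\bf Step 3: }{\it Gaussian decay.} Let $\xi=x/\sqrt t$
and $\tau=\log t\le0$. Write $(v_1,v_2)=t^{-1/2}V(\xi,\tau)$ and
$W=\partial_1V_2-\partial_2V_1$. With $G=(4\pi)^{-1}e^{-|\xi|^2/4}$ and
$U_1=U(\cdot,1)$, we have
\begin{equation}\label{Weq}
  \partial_\tau W + U_1\cdot\nabla W - \cL W \,=\, -\alpha V\cdot\nabla G\,,
  \qquad \cL = \Delta+\tfrac12\xi\cdot\nabla+1\,.
\end{equation}
All derivatives of $V$ are bounded, and $|V|\le C(1+|\xi|)^{-5/2}$.
Interpolation on unit balls therefore gives $|W|\le C(1+|\xi|)^{-9/4}$,
uniformly in $\tau$. For $|\xi|\ge9$ we compute
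\begin{align*}
  \cL\,e^{-|\xi|^2/5} \,&=\, \tfrac15\bigl(1-\tfrac15|\xi|^2\bigr)
  e^{-|\xi|^2/5} \,\le\, -e^{-|\xi|^2/5}\,, \\
  \cL\,|\xi|^{-9/4} \,&=\, \bigl(\tfrac{81}{16}|\xi|^{-2}-\tfrac18\bigr)
  |\xi|^{-9/4} \,\le\, -\tfrac1{16}|\xi|^{-9/4}\,.
\end{align*}
The operator $U_1\cdot\nabla$ annihilates radial functions, and the
right-hand side of \eqref{Weq} is $\cO(e^{-|\xi|^2/5})$. The maximum
principle in the region $|\xi|\ge9$, $\tau_0\le\tau\le0$ thus yields
\[
  |W(\xi,\tau)| \,\le\, C\bigl(e^{-|\xi|^2/5} + e^{-(\tau-\tau_0)/16}
  |\xi|^{-9/4}\bigr)\,,
\]
with $C$ independent of $\tau_0$. Letting $\tau_0\to-\infty$, we find
$|W|\le Ce^{-|\xi|^2/5}$. By interpolation, the first two derivatives of
$W$ are $\cO(e^{-|\xi|^2/6})$.

\medskip\noindent{\bf Step 4: }{\it Conclusion.} By Step~3, $W(\tau)$ is
bounded in the Hilbert space $H=L^2(\R^2,G^{-1}{\rm d}\xi)$. The decay of
$V$ shows that $\int W=0$, and that $V$ is given by the planar Biot-Savart
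law. For such $W$ one has
\[
  \langle\cL W,W\rangle_H \le -\tfrac12\|W\|_H^2\,, \qquad
  \langle U_1\cdot\nabla W,W\rangle_H = 0\,, \qquad
  \langle V\cdot\nabla G,W\rangle_H = -\tfrac12\int(\xi\cdot V)W = 0\,.
\]
The first relation is the spectral gap of the harmonic oscillator. The
other two are proved in \cite[Lemma~4.8]{GW}. Consequently
$\|W(\tau)\|_H\le e^{-(\tau-\tau_0)/2}\|W(\tau_0)\|_H$ for all
$\tau_0<\tau$. Hence $W=0$ and $V=0$.
\end{proof}

\subsection{Translation invariant solutions}\label{sec32}

We recall the following result \cite[Proposition~1.3]{GW}. A solution of
the planar vorticity equation in $C^0((0,T),L^1\cap L^\infty)$ that is
bounded in $L^1$ and converges weakly to $\alpha\delta_0$ as $t\to0$ is
equal to $\alpha(4\pi t)^{-1}e^{-|x|^2/(4t)}$.

\begin{prop}\label{invariant}
Let $u$ be a global critical solution originating from a straight filament.
If $u$ is invariant under translations along the filament, then $u$ is the
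Oseen column.
\end{prop}

\begin{proof}
Since $\partial_3u=0$, the bound on $[\omega]_1$ gives
$\|\omega_3(t)\|_{L^1(\R^2)}\le K$. The function $\omega_3$ solves the
planar vorticity equation, and $(u_1,u_2)$ is its Biot-Savart velocity
because $[u]_2<\infty$. Duhamel's formula shows that $\omega_3$ is
continuous in $L^1\cap L^\infty$ for $t>0$. The result just quoted then
gives $v:=u-U=u_3e_3$. As $\div(v\otimes v)=0$, we have
$v+\cB(U,v)=-\frac12\cB(v,v)=0$, and Proposition~\ref{linear} applies.
\end{proof}

\section{Weighted energy estimates for weak filaments}\label{sec4}

We now remove the invariance assumption when the circulation is small. The
competing solution need not be small. The case $\alpha=0$ is included, and
it is the one that handles blow-up at the symmetry axis.

\begin{prop}\label{small}
There is a universal $\alpha_0>0$ such that every global critical solution
originating from a straight filament of circulation $|\alpha|\le\alpha_0$
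is the Oseen column.
\end{prop}

Let $u$ be such a solution, with $|\alpha|\le1$ and with the filament in
arbitrary position. Let $U$ be the corresponding column and $v=u-U$. We
define
\[
  E(x_0,R,t) \,=\, \int_{\R^3}|v(x,t)|^2\,\frac{R}{R^2+|x-x_0|^2}\dd x\,.
\]
This quantity is invariant under translations and under the scaling of the
equation. These symmetries reduce any estimate on $E$ to the case $x_0=0$,
$R=1$, where
\[
  E(0,1,t) \,=\, \|v(t)\|_\phi^2 \,:=\, \int|v|^2\phi\dd x\,, \qquad
  \phi(x)=(1+|x|^2)^{-1}\,.
\]
Note that $|\nabla\phi|\le2\phi^{3/2}$ and $|\Delta\phi|\le C\phi$. The
weights $\phi$ and $\phi^{6/5}$ belong to the Muckenhoupt class $A_1$. So
the Riesz transforms $R_j$ are bounded on $L^2(\phi)$ and on
$L^{6/5}(\phi^{6/5})$, the Hardy-Littlewood maximal operator $f\mapsto f^*$
is bounded on $L^2(\phi)$, and $\phi^*\le C\phi$; see
\cite[Chapter~V]{St}. Except in Lemma~\ref{finite}, all constants $C$ in
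this section are universal.

\subsection{The relative energy}\label{sec41}

\begin{lem}\label{finite}
One has $\sup_{x_0,R,t}E(x_0,R,t)\le C(K)$. Moreover
$\|\nabla u(t)\|_\phi^2\le C(K)/t$.
\end{lem}

\begin{proof}
Let $F(t)=\int_0^te^{(t-s)\Delta}(\omega\times u)(s)\dd s$. We have
$[\omega\times u]_1\le Cs^{-1/2}$ and $\|\omega\times u\|_{L^\infty}\le
Cs^{-3/2}$. By \eqref{elem}, $[F(t)]_1\le Ct^{1/2}$ and
\[
  \|F(t)\|_{L^\infty} \,\le\, C\int_0^{t/2}\frac{{\rm d}s}{(t-s)\sqrt s} +
  C\int_{t/2}^t\frac{{\rm d}s}{s^{3/2}} \,\le\, \frac{C}{\sqrt t}\,.
\]
Thus $[\,|F|^2]_1\le C$. Summing over dyadic shells, we see that $F$, and
hence $\PP F$, is bounded in $L^2$ with the weight $R(R^2+|x-x_0|^2)^{-1}$,
uniformly in $x_0,R,t$. In particular $[\PP F]_2<\infty$. Taking the curl
of \eqref{uint} gives $\curl v=-\curl F$. Therefore $v=-\PP F$, which
proves the first claim. The second one follows in the same way from
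$[\,|\omega|^2]_1\le C/t$, since $\nabla u$ is obtained from $\omega$ by
Riesz transforms.
\end{proof}

For $h\ge0$, the shifted column $U^h(t)=U(t+h)$ is again a solution of
\eqref{NS}. We set
\[
  w=u-U^h\,, \qquad y(t)=\|w(t)\|_\phi^2\,, \qquad
  D(t)=\|\nabla w(t)\|_\phi^2\,.
\]

\begin{lem}\label{energy}
There is a universal $c_0>0$ such that, if $0<t_0<t_1\le1$ and
\begin{equation}\label{enhyp}
  \alpha^2\log\frac{t_1+h}{t_0+h} \,\le\, 1\,, \qquad t_1\,y(t_0)^2\le c_0\,,
\end{equation}
then $y(t_1)+\int_s^{t_1}D\dd t\le Cy(s)$ for all $s\in[t_0,t_1]$.
\end{lem}

\begin{proof}
By the integral equation,
\[
  \partial_tw-\Delta w+(u\cdot\nabla)w+(w\cdot\nabla)U^h+\nabla\Pi \,=\, 0\,,
\]
where $\Pi=\Pi_1+\Pi_2$, $\Pi_1=R_iR_j(w_iw_j)$ and
$\Pi_2=2R_iR_j(U^h_iw_j)$. For $t>0$, the fields $u$ and $U^h$ are bounded,
and $w$, $\nabla w$, $\Pi$ belong to $L^2(\phi)$. We may therefore multiply
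by $w\phi$ times a cutoff and remove the cutoff. This gives
\[
  \tfrac12y'+D \,=\, \int\Bigl(\tfrac12|w|^2\Delta\phi + \bigl(\tfrac12|w|^2u
  +\Pi w+(U^h\!\cdot w)w\bigr)\cdot\nabla\phi + \phi\,U^h\!\cdot(w\cdot\nabla)w
  \Bigr)\dd x\,.
\]
Let $m=\|U^h\|_{L^\infty}\le C|\alpha|(t+h)^{-1/2}$, and write $u=w+U^h$.
The terms containing $\Delta\phi$, $U^h$ or $\Pi_2$ are bounded by
$C(1+m)y+m\sqrt{yD}$. For the others, set $f=\phi^{1/2}w$. Sobolev's
inequality gives $\|f\|_{L^6}^2\le C(y+D)$, so
\begin{align*}
  \int\bigl(|w|^3+|\Pi_1||w|\bigr)\phi^{3/2}\dd x \,&\le\, \|f\|_{L^3}^3 +
  \|\phi\Pi_1\|_{L^{6/5}}\|f\|_{L^6} \\
  \,&\le\, \|f\|_{L^3}^3 + C\|f\|_{L^2}\|f\|_{L^3}\|f\|_{L^6}
  \,\le\, Cy^{3/4}(y+D)^{3/4}\,.
\end{align*}
By Young's inequality,
\[
  y'+D \,\le\, C_1\Bigl(1+\frac{\alpha^2}{t+h}+y^2\Bigr)y\,.
\]
As long as $\int_{t_0}^ty^2\le1$, this implies $y(t)\le e^{3C_1}y(t_0)$. If
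$c_0<e^{-6C_1}$, that condition therefore persists up to time $t_1$.
Gronwall's lemma on $[s,t_1]$ completes the proof.
\end{proof}

\subsection{An inequality of Nash type}\label{sec42}

Let $\kappa\in(0,1/4)$ be a universal constant, to be fixed below. We call
a number $A>0$ {\em admissible} if
\begin{equation}\label{admissible}
  E(x_0,R,t)\le A \qquad\hbox{for all $x_0,R,t$ such that}\quad
  t\le\frac{\kappa R^2}{(1+A)^2}\,.
\end{equation}
By Lemma~\ref{finite}, all sufficiently large numbers are admissible. We
shall prove that $A/2$ is admissible whenever $A$ is. The exponent $4/5$ in
the next lemma is less than one, and this is what makes $\alpha_0$
independent of $K$.

\begin{lem}\label{nash}
Let $A$ be admissible and $L=\kappa^{-1/2}(1+A)^{4/5}$. For
$t\le\kappa(1+A)^{-2}$, one has
\[
  \|v(t)\|_\phi^2 \,\le\, C\kappa^{1/2}A + CLt\,\|\nabla v(t)\|_\phi^2\,.
\]
\end{lem}

\begin{proof}
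Let $\rho=\sqrt{Lt}$. Since $v-e^{\rho^2\Delta}v=-\int_0^{\rho^2}\div
e^{\sigma\Delta}\nabla v\dd\sigma$, we have $|v-e^{\rho^2\Delta}v|\le
C\rho|\nabla v|^*$. This accounts for the last term in the statement.

For the low frequencies we use $v=-\cB(U,v)-\frac12\cB(v,v)$. With
$k(x)=(|x|+\rho)^{-4}$, we get
\begin{equation}\label{low}
  |e^{\rho^2\Delta}v(t)| \,\le\, C\int_0^t\Bigl(k*|v(s)|^2 +
  \frac{|\alpha|}{\sqrt s}\,k*|v(s)|\Bigr)\dd s\,.
\end{equation}
The kernel $k$ is radially decreasing, so $k*f\le C\rho^{-1}f^*$. Also
$\|v(s)\|_\phi^2\le A$ for $s\le t$. The second term in \eqref{low}
therefore contributes at most $CAt/\rho^2=CA/L\le C\kappa^{1/2}A$ to
$\|e^{\rho^2\Delta}v(t)\|_\phi^2$.

To treat the first term, let $g=k*|v(s)|^2$ and $R_0=\rho+(1+A)
\sqrt{t/\kappa}$. Since $k(x)\le2R_0^2\rho^{-4}(R_0^2+|x|^2)^{-1}$,
condition \eqref{admissible} with $R=R_0$ gives $\|g\|_{L^\infty}\le
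2AR_0\rho^{-4}$. On the other hand,
\[
  \int g\phi\dd x \,=\, \int|v(s)|^2(k*\phi)\dd x \,\le\, CA\rho^{-1}\,.
\]
Thus $\|g\|_\phi^2\le CA^2R_0\rho^{-5}$, and the first term contributes at
most
\[
  Ct^2A^2R_0\rho^{-5} \,=\, CA^2\bigl(L^{-2}+(1+A)\kappa^{-1/2}L^{-5/2}\bigr)
  \,\le\, CA(\kappa+\kappa^{3/4})\,. \qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{small}}\label{sec43}

Set $\alpha_0=\kappa^{3/4}$, and let $A$ be admissible. By invariance, to
prove that $A/2$ is admissible it suffices to show that
\begin{equation}\label{goal}
  \|v(t_1)\|_\phi^2\le A/2 \qquad\hbox{whenever}\quad
  t_1\le4\kappa(1+A)^{-2}\,.
\end{equation}
Let $L$ be as in Lemma~\ref{nash}, and define
\[
  N=\kappa^{-1/2}L\,, \qquad t_0=\tfrac14e^{-N}t_1\,, \qquad
  h=\begin{cases}0&\hbox{if }A\le1\,,\\ t_1&\hbox{if }A>1\,.\end{cases}
\]
If $A\le1$, then $N\le2/\kappa$. So in both cases the first condition in
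\eqref{enhyp} holds when $\kappa$ is small.

We claim that
\begin{equation}\label{shift}
  \|U(t)-U^h(t)\|_\phi^2 + Lt\,\|\nabla(U(t)-U^h(t))\|_\phi^2 \,\le\,
  C\kappa^{1/2}A\,, \qquad t_0\le t\le t_1\,.
\end{equation}
This is trivial if $A\le1$. In general, on a plane orthogonal to the
filament, \eqref{Oseen} gives
\[
  \int_{\R^2}|U(t)-U(t+h)|^2 = \frac{\alpha^2}{4\pi}\log\frac{(2t+h)^2}
  {4t(t+h)}\,, \qquad \int_{\R^2}|\nabla U(t)|^2=\frac{\alpha^2}{8\pi t}\,.
\]
The integral of $\phi$ along any line is at most $\pi$. If $A>1$, the
left-hand side of \eqref{shift} is therefore bounded by
$C\alpha^2(N+L)\le C\kappa^{1/2}(1+A)^{4/5}\le C\kappa^{1/2}A$.

By \eqref{admissible} and \eqref{shift}, we have $y(t_0)\le CA$. Hence
$t_1y(t_0)^2\le C\kappa\le c_0$ for small $\kappa$, and Lemma~\ref{energy}
gives $\int_{t_0}^{t_1}D\dd t\le CA$. Since $\int_{t_0}^{t_1/4}{\rm d}t/t=N$,
there is a time $s\in[t_0,t_1/4]$ at which
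\[
  LsD(s) \,\le\, CAL/N \,=\, C\kappa^{1/2}A\,.
\]
Lemma~\ref{nash} applies at time $s$. Together with \eqref{shift}, it gives
$y(s)\le C\kappa^{1/2}A$. Using Lemma~\ref{energy} on $[s,t_1]$ and
\eqref{shift} once more, we arrive at $\|v(t_1)\|_\phi^2\le
C\kappa^{1/2}A$. All constants are independent of $\kappa$, so we can now
fix $\kappa$ such that \eqref{goal} holds.

By induction, $2^{-n}A$ is admissible for every $n$. Hence $E(0,R,t)=0$
whenever $t\le\kappa R^2(1+A)^{-2}$. As $R$ is arbitrary, $v=0$. \QED

\section{Proofs of the main results}\label{sec5}

\subsection{Existence and uniqueness}\label{sec51}

The results above combine into a criterion that makes no reference to
symmetry.

\begin{prop}\label{criterion}
Let $u^1,u^2$ be critical solutions on $(0,T]$ with the same initial
vorticity $\omega_0$, and assume that all their tangent flows are Oseen
columns. Then the equation $v+\cB(\bar u,v)=0$, with
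$\bar u=\frac12(u^1+u^2)$, has no nonzero solution in $Y_T$. In particular
$u^1=u^2$. Moreover
\begin{equation}\label{heat}
  \sqrt t\,\|u^1(t)-e^{t\Delta}u_0\|_{L^\infty} +
  t\|\omega^1(t)-e^{t\Delta}\omega_0\|_{L^\infty} \,\xrightarrow[t\to0]{}\,0\,.
\end{equation}
\end{prop}

\begin{proof}
Suppose there is a nonzero solution, and apply Lemma~\ref{blowup}. The
tangent flows $u^1_\infty$ and $u^2_\infty$ have the same initial
vorticity, so they are the same Oseen column. This contradicts
Proposition~\ref{linear}. The equality $u^1=u^2$ then follows from
\eqref{diff}.

If \eqref{heat} fails along points $(x_n,t_n)$ with $t_n\to0$, we rescale
with $\lambda_n=\sqrt{t_n}$. By Lemma~\ref{critical}, we obtain a tangent
flow that differs from the heat flow of its initial data. This is
impossible for an Oseen column.
\end{proof}

Let $u$ satisfy the assumptions of Theorem~\ref{thm2}. We check that each
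tangent flow $u_\infty$ is an Oseen column, using Lemma~\ref{tangent}. If
the initial vorticity of $u_\infty$ is zero, or comes from an atom
satisfying (a), this follows from Proposition~\ref{small}. In case (c) it
is assumed. In case (b), for fixed $(x,t)$, the point $x_n+\lambda_nx$ lies
within $\cO(\lambda_n)$ of $\cC_p$. So $(e\cdot\nabla)u_\infty=0$ for
$e=\lim e_\theta(x_n)$, and Proposition~\ref{invariant} applies.

An axisymmetric field, with or without swirl, satisfies
\begin{equation}\label{axi}
  (e_\theta\cdot\nabla)u \,=\, r^{-1}e_3\times u\,.
\end{equation}
Hence axisymmetric critical solutions satisfy (b) at every atom. By
Section~\ref{sec21} and Proposition~\ref{criterion}, this proves the
uniqueness claim in Theorem~\ref{thm1}. It also proves Theorem~\ref{thm2},
once $u^\mu$ is known to exist.

For existence, choose $\mu_n\in L^1(\Omega)$ such that $\mu_n\weakto\mu$
and $\|\mu_n\|_{L^1}\le\|\mu\|_\tv$. The corresponding global solutions are
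critical with a common bound. By Lemma~\ref{critical}, a subsequence
converges to a global critical solution with initial vorticity
$\omega_0^\mu$. The limit is axisymmetric without swirl, and Fatou's lemma
gives
\begin{equation}\label{L1}
  \|\omega_\theta(t)\|_{L^1(\Omega)} \,\le\, \|\mu\|_\tv\,.
\end{equation}
By \eqref{Sest} and \eqref{apriori}, we may pass to the limit in
\eqref{omint} by dominated convergence. That formula also gives continuity
in $L^1\cap L^\infty$ for $t>0$. Finally $\omega_\theta(t)\to\mu$ in the
sense of distributions on $\Omega$, hence weakly in view of \eqref{L1}.

\subsection{Lipschitz dependence}\label{sec52}

Let $\delta(\mu,\mu')=\|e^{t\Delta}(u_0^\mu-u_0^{\mu'})\|_{Y_\infty}$. By
\eqref{morrey} and \eqref{elem}, $\delta(\mu,\mu')\le C\|\mu-\mu'\|_\tv$.

\begin{prop}\label{uniform}
For every $M>0$ there exist $\epsilon_1,C>0$ with the following property.
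Suppose $\|\mu\|_\tv,\|\mu'\|_\tv\le M$ and $\delta(\mu,\mu')\le
\epsilon_1$, and let $\bar u=\frac12(u^\mu+u^{\mu'})$. Then
\[
  \|v\|_{Y_T} \,\le\, C\|v+\cB(\bar u,v)\|_{Y_T} \qquad\hbox{for all }
  T\in(0,\infty] \hbox{ and all } v\in Y_T\,.
\]
\end{prop}

\begin{proof}
Otherwise there exist $\mu_n,\mu_n',T_n,v_n$ such that
$\delta(\mu_n,\mu_n')\to0$, $\|v_n\|_{Y_{T_n}}=1$, and
$\|v_n+\cB(\bar u_n,v_n)\|_{Y_{T_n}}\to0$. Choose points $(x_n,t_n)$ at
which $\sqrt t\,|v_n|\ge1/2$. The assumptions are invariant under scaling,
vertical translations and rotations about the axis. So we may suppose that
$t_n=1$ and $x_n=(r_n,0,0)$ with $r_n\ge0$.

Move the origin to $x_n$ and restrict to times $t\le1$. Along a
subsequence, $u^{\mu_n}$ and $u^{\mu_n'}$ converge to critical solutions
$u^1$ and $u^2$. These have the same initial data, because
$\delta(\mu_n,\mu_n')\to0$. By Lemma~\ref{bilinear}, $v_n$ converges
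locally uniformly, along a further subsequence, to a nonzero solution of
$v+\cB(\bar u,v)=0$, where $\bar u=\frac12(u^1+u^2)$.

We may assume that $r_n$ converges in $[0,\infty]$. If the limit is finite,
$u^1$ and $u^2$ are axisymmetric about a vertical axis. Their initial
vorticity is a translate of $\omega_0^\mu$, where $\mu$ is a weak limit of
$\mu_n$ in $\cM(\Omega)$. Their tangent flows are then Oseen columns by
Section~\ref{sec51}.

If $r_n\to\infty$, then $u^1$ and $u^2$ do not depend on $x_2$, by
\eqref{axi}. Their initial vorticity is $e_2\dd\mu(x_1,x_3)\dd x_2$, where
$\mu$ is a weak limit on $\R^2$ of the translated measures $\mu_n$. Their
tangent flows are Oseen columns by Lemma~\ref{tangent} and
Proposition~\ref{invariant}.

In both cases we contradict Proposition~\ref{criterion}.
\end{proof}

Estimate \eqref{lip2} follows from \eqref{diff} and
Proposition~\ref{uniform} if $\delta(\mu,\mu')\le\epsilon_1$, and from
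\eqref{apriori} and \eqref{L1} otherwise. To return to the vorticity we use
the following lemma, proved in Section~\ref{sec6}. For a scalar function
$w$ and a vector field $g$ on $\Omega\times(0,T]$, we denote
\[
  |w|_T=\sup_{t\le T}\bigl(\|w\|_{L^1(\Omega)}+t\|w\|_{L^\infty(\Omega)}
  \bigr)\,, \qquad |g|_T'=|\sqrt t\,g|_T\,.
\]

\begin{lem}\label{vort}
Let $\|\mu\|_\tv\le M$ and $m\in\cM(\Omega)$. Assume that $v\in Y_T$
satisfies $\curl v=we_\theta$, where $|w|_T<\infty$ and
\[
  w(t) \,=\, S(t)m-\int_0^tS(t-s)\div_*(u^\mu w+g)(s)\dd s\,.
\]
Then $|w|_T\le C(M)\bigl(\|m\|_\tv+\|v\|_{Y_T}+|g|_T'\bigr)$.
\end{lem}

We apply this with $v=u^\mu-u^{\mu'}$, $m=\mu-\mu'$ and
$g=v\,\omega_\theta^{\mu'}$. Since $|g|_T'\le C(M)\|v\|_{Y_T}$, estimate
\eqref{lip1} follows from \eqref{lip2}.

\subsection{Behavior for short times}\label{sec53}

The first claim in Theorem~\ref{thm1}(ii) follows from \eqref{heat} when
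$q=\infty$. The other cases follow by interpolation with the $L^1$ bound.

Now let $\mu=\sum\Gamma_i\delta_{p_i}$ and $u=u^\mu$. Let $u_i$ and
$\omega_i$ be the velocity and the scalar vorticity of the solution with
data $\Gamma_i\delta_{p_i}$. By Theorem~1.1, Proposition~3.7 and Lemma~4.1
of \cite{GS2}, each $\omega_i$ satisfies \eqref{short} with $N=1$ and
$d=\infty$, and for all $t>0$
\begin{equation}\label{single}
  |\omega_i(p,t)| \,\le\, \frac Ct\,e^{-|p-p_i|^2/(8t)}\,, \qquad
  |u_i(p,t)| \,\le\, \frac{C}{\sqrt t+|p-p_i|}\,,
\end{equation}
with $C$ depending only on $\Gamma_i$. It remains to prove that
$w=\omega_\theta^\mu-\sum\omega_i$ satisfies $|w|_T\le C\sqrt T/d$.

The field $v=u-\sum u_i$ is bounded in $Z_\infty$ and solves
\[
  v+\cB(u,v) \,=\, \tfrac12\cB(v,v)-\sum_{i<j}\cB(u_i,u_j)\,.
\]
For $i\ne j$, \eqref{single} gives $|u_i||u_j|\le C/(d\sqrt t)$, hence
$\|\cB(u_i,u_j)(t)\|_{L^\infty}\le C/d$. By Proposition~\ref{uniform} with
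$\mu'=\mu$, and by \eqref{Best}, the function $\eta(T)=\|v\|_{Y_T}$
satisfies
\[
  \eta(T) \,\le\, C\bigl(\eta(T)^{3/2}+\sqrt T/d\bigr)\,.
\]
This function is continuous, and it tends to zero as $T\to0$ by
\eqref{heat}. Therefore $\eta(T)\le C\sqrt T/d$ as long as $\sqrt T/d$ is
small. The same bound holds for larger $T$, because $\eta$ is bounded.

Finally, we apply Lemma~\ref{vort} with $m=0$ and $g=v\sum_j\omega_j+
\sum_{i\ne j}u_i\omega_j$. For $i\ne j$ we have
\[
  d \,\le\, (\sqrt t+|p-p_i|)\,(1+|p-p_j|/\sqrt t)\,,
\]
so \eqref{single} yields $|u_i\omega_j|_T'\le C\sqrt T/d$. Hence
$|w|_T\le C\sqrt T/d$, and Theorem~\ref{thm1} is proved. \QED

\subsection{Three-dimensional stability}\label{sec54}

We prove Theorem~\ref{thm3}. In the situation of (i), the difference
$v=u-u^\mu$ belongs to $Z_T$ and solves $v+\cB(u^\mu,v)=-\frac12\cB(v,v)$.
Choose $T'$ such that $\|v\|_{Y_{T'}}\le2\epsilon$. By \eqref{Best},
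\[
  \|v\|_{Z_{T'}} \,\le\, C\epsilon\bigl(\|u^\mu\|_{Z_{T'}}+\|v\|_{Z_{T'}}
  \bigr)\,,
\]
so $\|v\|_{Z_{T'}}\le C(M)\epsilon$ if $\epsilon$ is small.
Proposition~\ref{uniform} then gives $\|v\|_{Y_{T'}}\le C(M)\epsilon
\|v\|_{Y_{T'}}$. If $\epsilon$ is small enough, $v=0$ on $(0,T']$, and
hence on $(0,T]$ by the argument in \eqref{gronwall}.

For (ii), consider the operators $\mathcal T_\lambda=I+\cB(u^{\lambda\mu},
\cdot)$ on $Y_\infty$, for $\lambda\in[0,1]$. By Theorem~\ref{thm1}(i) and
\eqref{morrey}, the map $\lambda\mapsto u^{\lambda\mu}$ is Lipschitz into
$Z_\infty$. So $\mathcal T_\lambda$ is continuous in operator norm. It is
uniformly bounded from below by Proposition~\ref{uniform}, and
$\mathcal T_0=I$. By the method of continuity, $\mathcal T_1$ is invertible
and $\|\mathcal T_1^{-1}\|\le C(M)$.

Let $X\subset Y_\infty$ be the space defined by the norm
\[
  \|v\|_X \,=\, \|v\|_{Y_\infty}+\sup_{x,R}\Bigl(\frac1{R^3}\int_0^{R^2}\!
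  \int_{B_{x,R}}|v|^2\Bigr)^{1/2}\,.
\]
Koch and Tataru \cite{KT} proved that $\|e^{t\Delta}v_0\|_X\le
C\|v_0\|_{\BMO^{-1}}$ and $\|\cB(v,v')\|_X\le C\|v\|_X\|v'\|_X$. The space
$Z_\infty$ embeds in $X$, because $\int_{B_{x,R}}|v(t)|^2\le t^{-1/2}R^2
\|v\|_{Z_\infty}^2$. The identity
\[
  \mathcal T_1^{-1}f \,=\, f-\cB(u^\mu,\mathcal T_1^{-1}f)
\]
and \eqref{Best} therefore show that $\mathcal T_1^{-1}$ is bounded on $X$,
with norm at most $C(M)$. For small $\epsilon$, the map
\[
  v \,\mapsto\, \mathcal T_1^{-1}\bigl(e^{t\Delta}v_0-\tfrac12\cB(v,v)\bigr)
\]
is a contraction on a ball of $X$ of radius $C(M)\|v_0\|_{\BMO^{-1}}$. If
$v$ is its fixed point, $u=u^\mu+v$ solves the integral equation in
\eqref{uint} with data $u_0^\mu+v_0$. This solution is bounded for positive
times, hence smooth. \QED

\section{Appendix}\label{sec6}

\subsection{Proof of Lemma~\ref{bilinear}}

Summing over dyadic shells, we find
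\[
  \int\frac{|u(y)|}{(|x-y|+\sqrt\sigma)^4}\dd y \,\le\, C\min\Bigl(
  \frac{\|u\|_{L^\infty}}{\sigma^{1/2}},\frac{[u]_2}{\sigma}\Bigr) \,\le\,
  \frac{C\|u\|_{L^\infty}^{1/2}[u]_2^{1/2}}{\sigma^{3/4}}\,.
\]
The integrand at time $s$ in $\cB(u,v)(t)$ is therefore bounded by
\begin{equation}\label{majorant}
  C\|u\|_{Y_T}^{1/2}\|u\|_{Z_T}^{1/2}\|v\|_{Y_T}\,(t-s)^{-3/4}s^{-3/4}\,.
\end{equation}
This gives the first estimate in \eqref{Best}. By \eqref{elem}, the norm
$[\,\cdot\,]_2$ of the same integrand is at most
$C\|u\|_{Z_T}\|v\|_{Y_T}(t-s)^{-1/2}s^{-1/2}$, which gives the second one.

For $t\ge t_0>0$, the contributions of $s<\sigma$ and of $s>t-\sigma$ tend
to zero uniformly as $\sigma\to0$, by \eqref{majorant}. The remaining
integral is uniformly Lipschitz in $(x,t)$, because the derivatives of the
kernel are integrable at positive times. This proves equicontinuity, hence
compactness. The last claim follows by dominated convergence, first in
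space for fixed $s$, and then in time using \eqref{majorant}. \QED

\subsection{Proof of Lemma~\ref{critical}}

We have $\partial_t\omega=\Delta\omega-\curl(\omega\times u)$ and
$[\omega\times u]_1\le K^2t^{-1/2}$. For every test field $\varphi$, it
follows that
\begin{equation}\label{modulus}
  |\langle\omega(t)-\omega(s),\varphi\rangle| \,\le\, C(K,\varphi)\sqrt t\,,
  \qquad 0<s<t\le\min(1,T)\,.
\end{equation}
So $\omega_0$ exists and $[\omega_0]_1\le K$. Any weak limit point of
$u(s)$ as $s\to0$ has finite norm $[\,\cdot\,]_2$, zero divergence and curl
$\omega_0$. It is therefore equal to $u_0$.

For $0<s<t$, consider the field
\[
  u(t)-e^{(t-s)\Delta}u(s)+\int_s^te^{(t-\sigma)\Delta}\PP\div(u\otimes u)
  (\sigma)\dd\sigma\,.
\]
It is bounded, divergence-free, and has finite norm $[\,\cdot\,]_2$. Its
curl solves the heat equation with zero data at time $s$, so it vanishes,
as one sees by mollifying in space. Hence the field itself is zero. Letting
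$s\to0$ gives the integral equation in \eqref{uint}. The derivative bounds
are the standard smoothing estimates for bounded mild solutions
\cite[Section~4]{KNSS}, applied on time intervals of length $c(K)t$.

The compactness statement follows from these bounds and the
Arzel\`a-Ascoli theorem. Since \eqref{modulus} is uniform along the
sequence, the initial vorticities converge to that of the limit, and so do
the initial velocities. The uniform Morrey bounds control the tails, which
gives convergence of the heat flows. \QED

\subsection{Proof of Lemma~\ref{vort}}

Let $P=\sup_{t\le T}\|w\|_{L^1}$, $Q=\sup_{t\le T}t\|w\|_{L^\infty}$, and
$J=\|m\|_\tv+\|v\|_{Y_T}+|g|_T'$. For $0<\sigma\le1/2$, the semigroup
property gives
\[
  w(t) \,=\, S(\sigma t)w((1-\sigma)t)-\int_{(1-\sigma)t}^tS(t-s)
  \div_*(u^\mu w+g)(s)\dd s\,.
\]
The first term on the right, multiplied by $e_\theta$, equals
$\curl e^{\sigma t\Delta}v((1-\sigma)t)$. By \eqref{Sest} and
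\eqref{apriori},
\[
  Q \,\le\, C\sigma^{-1/2}J+C(M)\sigma^{1/2}(Q+J)\,.
\]
Choosing $\sigma$ small, we obtain $Q\le C(M)J$. Next,
\[
  \|u^\mu w\|_{L^1(\Omega)} \,\le\, \|u^\mu\|_{L^4(\Omega)}
  \|w\|_{L^{4/3}(\Omega)} \,\le\, C(M)\,s^{-1/2}P^{3/4}Q^{1/4}\,.
\]
The integral equation from time zero then yields $P\le CJ+C(M)P^{3/4}
Q^{1/4}$. Since $P$ is finite, we conclude that $P\le C(M)J$. \QED

\end{document}
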